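\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title[The optimal H\"older exponent for the Anderson--Bernoulli model]
{The optimal H\"older exponent for the Anderson--Bernoulli model:
dilute impurities and transparent dimers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the modulus of continuity of the integrated density of states (IDS)
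of the one-dimensional Anderson--Bernoulli model, in which a site carries an
impurity of strength $\lambda$ with probability $q\le\frac12$. The IDS is known
to be H\"older continuous, and Halperin observed that isolated clusters of
impurities limit the exponent. We prove that if $\lambda$ is bounded away from
zero and $q\lambda\log(2+\lambda)$ is small, then the optimal exponent is exactly
$|\log(1-q)|/\arccosh(1+\lambda/2)$, and that it is attained. This is one half of
the Halperin--Simon--Taylor bound. We also prove that the smallness condition is
sharp up to a constant: when $q\lambda\log\lambda\ge32$, the optimal exponent is
strictly smaller for a dense $G_\delta$ set of couplings. The loss is caused by
pairs of impurities that are transparent at the energy of a bound state.
The same results hold for the Lyapunov exponent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the problem}

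If the single-site law of a random Schr\"odinger operator has a bounded density,
the integrated density of states (IDS) is Lipschitz continuous. For a two-valued
potential on $\Z$ it is in general only H\"older continuous. Upper and lower
bounds on the exponent go back to the 1980s, but to our knowledge the optimal
exponent has not been found for any Bernoulli law. This article determines it
for dilute alloys. It also locates, up to a constant factor, the impurity
concentration at which the formula ceases to hold.

\subsection{The Anderson--Bernoulli model}

We consider the operator on $\ell^2(\Z)$ given by
\begin{equation}\label{eq:H}
(H_\omega\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda\omega_n\psi(n),\qquad\lambda>0 .
\end{equation}
The variables $\omega_n$ are independent, equal to $1$ with probability
$q\in(0,\frac12]$ and to $0$ with probability $p=1-q$. Any two-valued iid
potential is brought to this form by a shift and a reflection of the energy.
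The IDS
$N(E)=\E\langle\delta_0,\mathbf 1_{(-\infty,E]}(H_\omega)\delta_0\rangle$
is continuous, and it is locally constant off the almost sure spectrum
$\Sigma=[-2,2]\cup[\lambda-2,\lambda+2]$. The \emph{optimal H\"older exponent} is
\[
\alpha(\lambda,q):=\sup\{s\in(0,1] : N\text{ is $s$-H\"older continuous on }\R\}.
\]
We write $\gamma(E):=\arccosh(E/2)$ for $E\ge2$, and we set
\begin{equation}\label{eq:alphaH}
\gamma_*:=\gamma(\lambda+2),\qquad
\alpha_H:=\frac{\log(1/p)}{\gamma_*}=\frac{|\log(1-q)|}{\arccosh(1+\lambda/2)} .
\end{equation}

Le Page \cite{LP} proved that $\alpha(\lambda,q)>0$; see also Carmona, Klein, and
Martinelli \cite{CKM}, and Shubin, Vakilian, and Wolff \cite{SVW}. In the other
direction, Simon and Taylor \cite[Appendix 3]{ST} made an argument of Halperin
\cite{Ha} rigorous and obtained $\alpha(\lambda,q)\le2\alpha_H$. Nieuwenhuizen and
Luck \cite{NL} analyzed the underlying power-law singularities, non-rigorously,
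for binary harmonic chains. Bezerra and Duarte \cite{BD} proved a local upper
bound, entropy divided by Lyapunov exponent, for general finitely supported laws
on $SL(2,\R)$, and asked for corresponding lower bounds.

The strongest lower bounds concern weak coupling and energies inside $(-2,2)$.
There the local exponent tends to one as $\lambda\to0$, by work of Bourgain
\cite{B1} and of Hart and Vir\'ag \cite{HV}, and the IDS is differentiable for
certain small algebraic couplings \cite{B2}. These results do not cover the
energies $E>2$ at which Halperin's singularities occur.

\subsection{Transfer matrices and stationary measures}

The transfer matrices at energy $E$ are
\[
A_j=\begin{pmatrix}E-j\lambda&-1\\1&0\end{pmatrix},\qquad j=0,1 .
\]
We identify $\RP$ with $\R\cup\{\infty\}$ through $m=v_2/v_1$, so that $A_j$ acts
by $f_j(m)=(E-j\lambda-m)^{-1}$. For a word $w\in\{0,1\}^n$, we write
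$A_w=A_{w_1}\cdots A_{w_n}$, and $p_w$ is the probability of $w$. We have
\begin{equation}\label{eq:UV}
A_1=A_0U=VA_0,\qquad
U=\begin{pmatrix}1&0\\ \lambda&1\end{pmatrix},\quad
V=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix}.
\end{equation}
For $E>2$ we put $\rho=e^{-\gamma(E)}$ and $e_\pm=(1,\rho^{\pm1})$, so that
$A_0e_\pm=\rho^{\mp1}e_\pm$.

Let $\cP\eta=p(A_0)_*\eta+q(A_1)_*\eta$ for measures $\eta$ on $\RP$. The group
generated by $A_0,A_1$ contains $U$ and $V$, so it is noncompact and strongly
irreducible. The theorems of Furstenberg and Oseledets \cite{BL} then give the
following facts for every $E\in\R$.
\begin{enumerate}
\item[(F1)] There is a unique probability measure $\nu_E$ with $\cP\nu_E=\nu_E$.
It has no atoms, and $\cP^n\eta\to\nu_E$ weakly for every probability measure $\eta$.
\item[(F2)] Almost surely, $H_\omega\psi=E\psi$ has a nonzero solution that is
square summable at $+\infty$, unique up to a factor. The ratio
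$x_k=\psi(k+1)/\psi(k)$ depends only on $(\omega_i)_{i>k}$, satisfies
$x_{k-1}=f_{\omega_k}(x_k)$, and has law $\nu_E$.
\end{enumerate}

The increments of the IDS can be expressed through these measures.

\begin{lemma}\label{lem:incr}
Let $E<E'$, and let $m$, $m'$, $\omega_0$ be independent, with $m$ of law $\nu_E$
and $m'$ of law $\nu_{E'}$. Then
\[
N(E')-N(E)=\Pp\{E<\lambda\omega_0+m+m'<E'\}.
\]
\end{lemma}

This is a form of the rotation number formula of Duarte, Gorodetski, and Kleptsyn
\cite[Theorem 2.4]{DGK}. Appendix \ref{app:incr} contains a direct proof.

\subsection{Main results on the H\"older exponent}

\begin{theorem}[Exact exponent]\label{thm:exact}
For every $\lambda_0>0$ there is a constant $c_0>0$ such that, if
\begin{equation}\label{eq:dilute}
\lambda\ge\lambda_0\qquad\text{and}\qquad q\,\lambda\log(2+\lambda)\le c_0,
\end{equation}
then $N$ is H\"older continuous on $\R$ with exponent $\alpha_H$, and with no
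larger exponent.
\end{theorem}

Thus, for every fixed $\lambda>0$, we have $\alpha(\lambda,q)=\alpha_H$ for all
sufficiently small $q$. The next theorem shows that the second condition in
\eqref{eq:dilute} cannot be relaxed by more than a constant factor.

\begin{theorem}[Failure beyond the threshold]\label{thm:dimer}
Let $q\in(0,\frac12]$ and $E_c(\lambda)=\frac12(\lambda+\sqrt{\lambda^2+8})$. For all
$\lambda$ in a dense $G_\delta$ subset of $(1,\infty)$,
\[
\alpha(\lambda,q)\le\alpha_D:=\frac{1}{\gamma(E_c(\lambda))}\,\log\frac{1-p^2q^2}{p}.
\]
We have $\alpha_D\le(1-\frac q{16})\alpha_H$ whenever $q\lambda\log\lambda\ge32$.
For $q=\frac12$, we have $\alpha_D<\alpha_H$ whenever $\lambda\ge9$.
\end{theorem}

A relative loss of order $q$ is the largest possible, and $\alpha_H$ always has
the correct order of magnitude.

\begin{theorem}[All concentrations]\label{thm:all}
For every $\lambda_0>0$ there are constants $c,C>0$ such that, for all
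$\lambda\ge\lambda_0$ and all $q\in(0,\frac12]$,
\[
\max\{c,\,1-Cq\}\,\alpha_H\le\alpha(\lambda,q)\le\alpha_H .
\]
\end{theorem}

\begin{remark}
(1) By the Thouless formula, the Lyapunov exponent and $\pi N$ are boundary
values of conjugate harmonic functions. By Privalov's theorem they have the same
H\"older exponents in $(0,1)$. The three theorems therefore hold for the
Lyapunov exponent as a function of the energy.

(2) We do not determine the exact value of $\alpha(\lambda,q)$ beyond the threshold.
In particular, we do not know whether $\alpha(\lambda,\frac12)=\alpha_H$ for
Lebesgue almost every large $\lambda$.
\end{remark}

\subsection{Outline}

Section \ref{sec:upper} contains the upper bounds. It refines the argument of
\cite{Ha,ST} and combines it with the critical energies of the random dimer and
polymer models \cite{DWP,JSS}. At $E_c$ the word $1010$ has transfer matrix $-I$,
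so copies of it can be inserted at will into the barrier around a bound state.

Section \ref{sec:energy} bounds Riesz energies of the stationary measures. The
contraction of such energies was used by Gorodetski, Kleptsyn, and Monakov
\cite{GKM} to obtain some positive exponent. We construct a weighted Schur test
that reaches the true exponent up to a relative error $O(q)$. This proves
Theorem \ref{thm:all}, and it proves Theorem \ref{thm:exact} away from the
edge $\lambda+2$.

No fixed error can be afforded near that edge. Section \ref{sec:edge} uses instead
the fact that impurities on the left and on the right of a bound state push its
energy in the same direction, so that their effects cannot cancel.

\subsection{Notation}

In Sections \ref{sec:energy} and \ref{sec:edge} we assume $\lambda\ge\lambda_0$.
There the positive constants $c,C$ and the $O$-terms depend only on $\lambda_0$,
and ``small'' means below a threshold depending only on $\lambda_0$. Constants
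written $C'$ may depend on $\lambda$, $q$, the exponent $s$, and locally boundedly
on the energy. The Euclidean norm is $|v|$. We use freely that
$q\le\log(1/p)\le2q$ and $\log(1+\lambda)\le\gamma_*\le\log(2+\lambda)$.

\section{Upper bounds: bound states and transparent dimers}\label{sec:upper}

\subsection{The IDS near a bound state}

\begin{defn}
An energy $E>2$ is a \emph{bound state energy} if $f_1^n(\rho)=\rho^{-1}$ for some
$n\ge1$, that is, if $E$ is an eigenvalue for the potential $\lambda\mathbf 1_{[1,n]}$.
\end{defn}

\begin{lemma}\label{lem:bound}
Let $E$ be a bound state energy. Set $\bar p=p/(1-p^2q^2)$ if $E(E-\lambda)=2$, and
$\bar p=p$ otherwise. Then, for all large integers $L$ and a constant $C'$
independent of $L$,
\[
N(E+C'\rho^{2L})-N(E-C'\rho^{2L})\ge\frac{\bar p^{\,2L}}{C'L}.
\]
In particular, $\alpha(\lambda,q)\le\log(1/\bar p)/\gamma(E)$.
\end{lemma}

\begin{proof}
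1. We define a set $\mathcal W$ of barriers. If $E(E-\lambda)\ne2$, it consists of
the single word $0^L$. If $E(E-\lambda)=2$, then $A_1A_0$ has trace zero, so
$A_{1010}=-I$. In this case $\mathcal W$ consists of the concatenations of $L$
blocks $0$ and at most $L$ blocks $1010$ in which the last block is $0$.

In both cases, each $w\in\mathcal W$ has length at most $5L$ and $A_w=\pm A_0^L$.
No word of $\mathcal W$ is a prefix of another, since the first letter of a block
identifies it. Moreover, $\sum_{w\in\mathcal W}p_w\ge\frac12\bar p^{\,L}$. Indeed,
in the second case the sum equals
\[
p^L\sum_{k=0}^L\binom{L+k-1}{k}x^k,\qquad x=p^2q^2\le\tfrac1{16}.
\]
The negative binomial law with weights $(1-x)^L\binom{L+k-1}{k}x^k$ has mean
$Lx/(1-x)\le L/15$, so Markov's inequality applies.

2. Suppose that $\omega_1=\dots=\omega_n=1$, with $n$ as in the definition, and that
$(\omega_{n+1},\dots,\omega_k)=w\in\mathcal W$. Let $\psi_+$ be the solution in (F2),
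and write $(\psi_+(k),\psi_+(k+1))=ae_++be_-$. Since $\nu_E$ has no atoms, $a\ne0$
almost surely. Hence the event
$|b|+\|\psi_+\|_{\ell^2[k,\infty)}\le C'|a|$, which depends only on
$(\omega_i)_{i>k}$, has probability at least $\frac12$ for a suitable $C'$. On this
event we normalize $a=\pm\rho^L$ so that
\[
(\psi_+(n),\psi_+(n+1))=A_w(ae_++be_-)=e_++O(\rho^{2L}).
\]
The matrices of the final segments of $w$ made of whole blocks are $\pm A_0^j$ with
$j\le L$. So $\psi_+$ is bounded on $[n,k]$ uniformly in $L$, and
$\|\psi_+\|^2_{\ell^2[n,\infty)}\le C'L$.

We impose the mirror image of these conditions on $\omega_0,\omega_{-1},\dots$.
This gives a solution $\psi_-$ with $\|\psi_-\|^2_{\ell^2(-\infty,n]}\le C'L$ and
$(\psi_-(1),\psi_-(0))=e_++O(\rho^{2L})$. All the conditions hold together with
probability at least $q^n\bar p^{\,2L}/16$.

3. Since $f_1^n(\rho)=\rho^{-1}$, there is a number $\beta$, independent of $L$, with
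\[
(\psi_-(n),\psi_-(n+1))=\beta e_++O(\rho^{2L}).
\]
Let $\psi$ be equal to $\psi_-$ on $(-\infty,n]$ and to $\beta\psi_+$ on
$[n+1,\infty)$. Then $\psi(1)\ge\frac12$, $\|\psi\|^2\le C'L$, and
$\|(H_\omega-E)\psi\|\le\delta:=C'\rho^{2L}$. Let $\Pi$ be the spectral projection of
$H_\omega$ on $[E-4\delta,E+4\delta]$. Then $\|(1-\Pi)\psi\|\le\frac14$, so
$\frac14\le|\langle\Pi\delta_1,\psi\rangle|\le\|\Pi\delta_1\|\,\|\psi\|$.
Taking the expectation of $\|\Pi\delta_1\|^2$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $t\mapsto(\lambda(t),E(t))$ be continuous on an interval. Suppose that $E(t)>2$
and $E(t)-\lambda(t)=2\cos k(t)$, where $k(t)\in(0,\pi)$ is strictly monotone. Then
$E(t)$ is a bound state energy at coupling $\lambda(t)$ for a dense set of $t$.
\end{lemma}

\begin{proof}
The substitution $m=\sin\theta/\sin(\theta+k)$ conjugates $f_1$ to the rotation
$\theta\mapsto\theta+k$ of $\R/\pi\Z$. Let $\theta_\pm(t)$ be continuous lifts of the
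points $\rho^{\pm1}$. The condition to be met is
$\theta_+(t)-\theta_-(t)+nk(t)\in\pi\Z$. On any subinterval, the left side varies
by more than $\pi$ once $n$ is large.
\end{proof}

Fix $\lambda>0$. By Lemma \ref{lem:dense}, bound state energies accumulate at
$\lambda+2$. Lemma \ref{lem:bound} then gives
\begin{equation}\label{eq:upper}
\alpha(\lambda,q)\le\alpha_H\qquad\text{for all }\lambda>0,\ 0<q\le\tfrac12 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:dimer}}

For $\lambda>1$ we have $E_c>2$, and $E_c-\lambda=2/E_c\in(0,1)$ is strictly
decreasing. By Lemma \ref{lem:dense}, $E_c$ is a bound state energy for a dense set
$\mathcal D$ of couplings. Let $\mathcal O_j$ be the set of $\lambda>1$ for which
there are energies $E<E'<E+1/j$ with
\[
N(E')-N(E)>(E'-E)^{\alpha_D+1/j}.
\]
The measure $dN$ has no atoms and depends weakly continuously on $\lambda$. Hence
$N(E)$ is continuous in $\lambda$, and $\mathcal O_j$ is open. It contains
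$\mathcal D$ by Lemma \ref{lem:bound}. On the dense $G_\delta$ set
$\bigcap_j\mathcal O_j$ we have $\alpha(\lambda,q)\le\alpha_D$.

It remains to compare $\alpha_D$ with $\alpha_H$. We have
$e^{\gamma(E_c)}=E_c-e^{-\gamma(E_c)}\ge E_c-2/E_c=\lambda$. Together with
$\log(1/p)\le q/p$, this gives
\[
\frac{\alpha_D}{\alpha_H}
\le\Big(1+\frac{\log(1-p^2q^2)}{\log(1/p)}\Big)\frac{\log(\lambda+2)}{\log\lambda}
\le\Big(1-\frac q8\Big)\Big(1+\frac2{\lambda\log\lambda}\Big).
\]
The right side is at most $1-q/16$ if $q\lambda\log\lambda\ge32$. For $q=\frac12$ and
$\lambda\ge9$, the middle expression is at most
$\frac{\log(15/8)}{\log2}\cdot\frac{\log11}{\log9}<0.99$. \qed

\section{Lower bounds: Riesz energies of the stationary measures}\label{sec:energy}

\subsection{Regular energies}

Let $0<s<1$. For finite positive measures on $\RP$ we set
\[
\langle\eta,\eta'\rangle=\iint|x\wedge y|^{-s}\,d\eta(x)\,d\eta'(y),\qquad
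\|\eta\|^2=\langle\eta,\eta\rangle,
\]
where points of $\RP$ are represented by unit vectors. Since $|x\wedge y|$ is a
chordal distance on a circle, this is a Riesz energy. It extends to an inner product
on differences of positive measures of finite energy \cite[Chapter I]{La}. On positive
measures the norm is monotone and weakly lower semicontinuous. The uniform measure
has finite norm. We write $|\eta|$ for the total mass.

For $\det g=\pm1$ we have $|gx\wedge gy|=|x\wedge y|$. Hence
$\pi(g)\eta:=g_*(|gx|^{-s}\eta)$ defines a representation by isometries, and
\begin{equation}\label{eq:dom}
g_*\eta\le\|g\|^s\,\pi(g)\eta\qquad\text{for }\eta\ge0 .
\end{equation}

\begin{defn}
An energy $E_0$ is \emph{$s$-regular} if $\|\nu_E\|$ is bounded for $E$ near $E_0$.
\end{defn}

An $s$-regular energy is $s'$-regular for all $s'<s$. To prove regularity, it suffices
to find $n\ge1$ and $\vartheta<1$ such that
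\begin{equation}\label{eq:drift}
\|\cP^n\eta\|\le\vartheta\|\eta\|+C'
\end{equation}
for all probability measures $\eta$ of finite energy and all $E$ near $E_0$. Indeed,
we may iterate from the uniform measure and use (F1). The norm in \eqref{eq:drift}
may be replaced by any comparable quantity.

\begin{lemma}\label{lem:reg}
If $E_0$ is $s$-regular, then $N$ is $s$-H\"older continuous near $E_0$.
\end{lemma}

\begin{proof}
Let $\delta=E'-E>0$ and $\iota_j(m')=E-j\lambda-m'$. The map $\iota_j$ is induced by a
matrix of determinant $-1$. The chordal distance of two points is at most their
distance in the coordinate $m$. Lemma \ref{lem:incr} therefore gives
\begin{equation}\label{eq:diag}
N(E')-N(E)\le\max_{j=0,1}\,(\nu_E\otimes\nu_{E'})\{(x,y):|x\wedge\iota_jy|\le\delta\}.
\end{equation}
The right side is at most
$\delta^s\max_j\langle\nu_E,(\iota_j)_*\nu_{E'}\rangle\le C'\delta^s\|\nu_E\|\,\|\nu_{E'}\|$.
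\end{proof}

\subsection{A spectral gap and the band $[-2,2]$}

The next lemma is an analogue, for Riesz energies, of the two-step estimate of \cite{SVW}.

\begin{lemma}\label{lem:gap}
There is $c_1>0$, depending only on $\lambda_0$, with the following property. For
$E\in\R$ and $s,\theta\in(0,1)$, let $T=(1-\theta)\pi(A_0)+\theta\pi(A_1)$. Then every
positive measure $\eta$ of finite energy satisfies
\[
\|T^2\eta\|\le\big(1-c_1\theta(1-\theta)\big)\|\eta\|+C'|\eta| .
\]
\end{lemma}

\begin{proof}
Let $\zeta=\pi(A_0)\eta$, and let $\zeta_1$ and $\zeta_2$ be its restrictions to
$\{|m|\le1\}$ and to the complement. Put $k=\lceil3/\lambda_0\rceil$. Since $U$ acts by
$m\mapsto m+\lambda$, the measures $\pi(U^{jk})\zeta_1$, $0\le j<16$, are carried by
fixed disjoint compact sets. Their average thus has norm at most
$\frac14\|\zeta\|+C'|\zeta|$. It follows that
\[
\langle\zeta,\zeta_1\rangle
=\frac1{16}\sum_{j=0}^{15}\langle\pi(U^{jk})\zeta,\pi(U^{jk})\zeta_1\rangle
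\le\|\zeta\|\Big(\frac14\|\zeta\|+C'|\zeta|+16k\|\pi(U)\zeta-\zeta\|\Big).
\]
Since $V$ acts by $1/m\mapsto1/m-\lambda$, the same holds with $\zeta_2$ and $V$.
Adding the two bounds, we see that either $\|\zeta\|\le C'|\zeta|$, in which case the
lemma is trivial, or
\begin{equation}\label{eq:move}
\|\pi(U)\zeta-\zeta\|+\|\pi(V)\zeta-\zeta\|\ge\frac{\|\zeta\|}{64k}.
\end{equation}
Let $\zeta'=(1-\theta)\zeta+\theta\pi(V)\zeta$, $X=\|\pi(V)\zeta-\zeta\|$, and
$Y=\|\pi(U)\zeta'-\zeta'\|$. By \eqref{eq:UV},
$T^2\eta=\pi(A_0)\big((1-\theta)\zeta'+\theta\pi(U)\zeta'\big)$, so
\[
\|T^2\eta\|^2=\|\eta\|^2-\theta(1-\theta)(X^2+Y^2).
\]
The left side of \eqref{eq:move} is at most $3X+Y$. Hence $X^2+Y^2\ge c\|\eta\|^2$.
\end{proof}

\begin{proposition}\label{prop:band}
(1) Every $E\in\Sigma$ is $c\alpha_H$-regular.

(2) There is $\eps_1\in(0,\lambda_0/2]$, depending only on $\lambda_0$, such that for
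small $q$ every $E\in[-2,2+\eps_1]$ is $\alpha_H$-regular.
\end{proposition}

\begin{proof}
Suppose that $\|A_w\|\le C'a_{w_1}\cdots a_{w_n}$ for all words $w$ and all energies near
$E$. Put $Z=pa_0^s+qa_1^s$ and $\theta=qa_1^s/Z$. By \eqref{eq:dom}, we have
$\cP^n\eta\le C'Z^nT^n\eta$. Lemma \ref{lem:gap} then gives \eqref{eq:drift} for a large
even $n$, provided that
\begin{equation}\label{eq:Z}
Z^2\big(1-c_1\theta(1-\theta)\big)<1 .
\end{equation}

For (1), take $a_0=a_1=\lambda+4$. Then $\theta=q$ and $Z\le e^{Cs\gamma_*}$, so
\eqref{eq:Z} holds for $s=c\alpha_H$.

For (2), let $\gamma_1=c_1\gamma(2+\lambda_0)/16$. Choose
$\eps_1\le\frac12\min\{1,\lambda_0\}$ with $\gamma(2+2\eps_1)<\gamma_1$. Then
$\|A_0^n\|\le Ce^{\gamma_1n}$ for $|E|\le2+2\eps_1$, so we may take $a_0=e^{\gamma_1}$
and $a_1=C(\lambda+4)$. For $s=\alpha_H$ we get $a_0^s\le e^{c_1q/8}$ and
$a_1^s=1+O(q)$. Thus $Z\le1+c_1q/8+O(q^2)$ and $\theta=q+O(q^2)$, and \eqref{eq:Z}
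holds for small $q$.
\end{proof}

\subsection{A Schur test and the impurity band}

By a \emph{weight} we mean a positive, continuous, even function on
$\R^2\setminus\{0\}$ that is homogeneous of degree $2s$.

\begin{lemma}\label{lem:schur}
Let $\Psi$ and $X$ be weights, and let $\Psi_1=\Psi\circ A_0$. If
\begin{equation}\label{eq:schur}
p^2\Psi_1(v)+X(v)+q^2\Psi_1(Uv)+\frac{p^2q^2\Psi_1(Uv)^2}{X(Uv)}<\Psi(v)
\qquad\text{for all }v\ne0,
\end{equation}
then $E$ is $s$-regular.
\end{lemma}

\begin{proof}
For a weight $\Phi$, put $[\eta]_\Phi=\|\sqrt\Phi\,\eta\|^2$, with $\Phi$ evaluated on unit
vectors. Homogeneity gives $[g_*\eta]_\Phi=[\eta]_{\Phi\circ g}$ for $g\in SL(2,\R)$. The
Cauchy--Schwarz inequality in $\R^2$, applied under the integral, gives
$[\eta]_\Phi+[\eta]_{\Phi'}\le[\eta]_{\Phi+\Phi'}$. For a probability measure $\eta$,
we have by \eqref{eq:UV}
\[
[\cP\eta]_\Psi=[\eta]_{p^2\Psi_1}+[\eta]_{q^2\Psi_1\circ U}
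+2pq\big\langle\sqrt{\Psi_1}\,\eta,\sqrt{\Psi_1}\,U_*\eta\big\rangle .
\]
Let $Y=p^2q^2\Psi_1^2/X$. The functions $pq\sqrt{\Psi_1(x)\Psi_1(y)}$ and
$\sqrt{X(x)Y(y)}$ agree on the diagonal, and the Riesz kernel is bounded away from the
diagonal. So, for any $\delta>0$, the last term is at most
\[
2(1+\delta)\big\langle\sqrt X\,\eta,\sqrt Y\,U_*\eta\big\rangle+C'_\delta
\le(1+\delta)\big([\eta]_X+[\eta]_{Y\circ U}\big)+C'_\delta .
\]
By compactness, the left side of \eqref{eq:schur} is at most $\vartheta\Psi(v)$ for some
$\vartheta<1$, also at nearby energies with the same $\Psi$ and $X$. Hence
$[\cP\eta]_\Psi\le(1+\delta)\vartheta[\eta]_\Psi+C'_\delta$. For small $\delta$ this gives
\eqref{eq:drift} for the quantity $[\eta]_\Psi^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:imp}
There is a constant $C_2$, depending only on $\lambda_0$, such that for small $q$ the
following holds. If $E\in\Sigma$, $E\ge2+\eps_1$, and
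\[
p^2e^{2s\gamma(E)}\le1-C_2q^2,
\]
then $E$ is $s$-regular.
\end{proposition}

\begin{proof}
We may assume equality in the hypothesis. Note that $s=O(q)$.

1. \emph{Coordinates.} Write $v=ae_++be_-$ and $z=b/a$. Then $A_0$ maps $(a,b)$ to
$(a/\rho,\rho b)$. The vector $v'=Uv$ has coordinates
\begin{equation}\label{eq:Uz}
a'=a-\kappa(a+b),\qquad b'=b+\kappa(a+b),\qquad
z'=\frac{\kappa+(1+\kappa)z}{1-\kappa-\kappa z},
\end{equation}
where $\kappa=\lambda/\sqrt{E^2-4}$. Since $|E-\lambda|\le2$ and $E\ge2+\eps_1$, we have
$c\le\kappa\le C$ and $\rho\le1-c$. The value $\kappa=1$ corresponds to the bound state of a
single impurity.

2. \emph{The weights.} Let $\chi(r)=r/(1+r)$, and define
\begin{gather*}
S(v)=4|ab|^s+Bq|b|^{2s},\qquad \Phi(v)=|a|^{2s}+S(v),\\
h(z)=1+\frac{\chi(|z|)+\chi(|1-\kappa|\,|z|)}{100},\qquad\Psi=h\Phi .
\end{gather*}
The second term in the numerator is omitted if $\kappa=1$. We will choose first $B$, then
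$C_2$, and then $q$ small. Put $D=\Psi-p^2\Psi_1$. Since $S\circ A_0\le S$ and
$1-p^2\ge1.9q$, we have
\begin{equation}\label{eq:D}
D(v)\ge C_2q^2|a|^{2s}+1.9\,q\,S(v)+\big(h(z)-h(\rho^2z)\big)\Phi(v).
\end{equation}
In particular $D\ge C_2q^2\Phi$, so $D$ is a weight. We take $X=\xi D$, where
$\xi:\RP\to[\frac14,\frac34]$ is continuous, equals $\frac14$ for $|z|\le1$, and equals
$\frac34$ for $|z|\ge2$.

We have $p^2\Psi_1+X\le\Psi\le1.02\,\Phi$. So the last two terms on the left side of
\eqref{eq:schur} add up to at most $1.1\,q^2\Phi(v')^2/X(v')$, and it suffices to prove
\begin{equation}\label{eq:goal}
\frac{1.1\,q^2\,\Phi(v')^2}{\xi(z')D(v')}<(1-\xi(z))\,D(v).
\end{equation}

3. \emph{Verification.} We normalize $\max\{|a|,|b|\}=1$. Then $\Phi(v')\le7$ for small $q$.
Fix a small $r_0$ and then a large $R$, both depending only on the bounds for $\kappa$.
Call a direction \emph{central} if $|z|$ or $|1-\kappa||z|$ belongs to $[R^{-1},R]$. Since
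\[
\chi(r)-\chi(\rho^2r)\ge\tfrac14(1-\rho^2)\min\{r,r^{-1}\},
\]
the bound \eqref{eq:D} gives $D\ge c\Phi$ in central directions. The constants $c,C$ in the
four cases below do not depend on $B$ or $C_2$.

\emph{Case 1: $r_0\le|z|\le r_0^{-1}$.} Here $v$ is central and $\Phi(v)\ge1$, so the right
side of \eqref{eq:goal} is at least $c$. The left side is at most $C/C_2$.

\emph{Case 2: $|z|>r_0^{-1}$.} By \eqref{eq:Uz}, $z'$ is close to $-(1+\kappa)/\kappa$, so
$v'$ is central. The left side is at most $Cq^2$. As $|b|=1$, the right side is at least
$Bq^2/4$.

\emph{Case 3: $|z|<r_0$ and $2\kappa|z|<|1-\kappa|$.} By \eqref{eq:Uz},
$|1-\kappa||z'|\in[\kappa/3,3\kappa]$, so $v'$ is central. The left side is at most $Cq^2$.
As $|a|=1$, the right side is at least $\frac34C_2q^2$.

\emph{Case 4: $|z|<r_0$ and $|1-\kappa|\le2\kappa|z|$.} Now $|a'|\le3\kappa|z|$ and
$\kappa/2\le|b'|\le3\kappa/2$, so $|z'|\ge2$. Hence $\xi(z')=1-\xi(z)=\frac34$, and
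\[
\Phi(v')\le\tfrac54S(v'),\qquad D(v')\ge1.9\,q\,S(v'),\qquad S(v')\le C^s(4|z|^s+Bq).
\]
Since $1.1\cdot\frac43\cdot\frac{25}{16}/1.9<1.21$, the left side is at most
$1.3\,q\,(4|z|^s+Bq)$ for small $q$. The right side is at least
$1.4\,q\cdot4|z|^s+\frac34C_2q^2$.

We choose $B$ large enough for Case 2, and then $C_2\ge2B$ large enough for Cases 1 and 3.
Then \eqref{eq:goal} holds in all cases.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

The upper bound is \eqref{eq:upper}. By Lemma \ref{lem:reg} and compactness, $N$ is
$s$-H\"older continuous on $\R$ if every $E\in\Sigma$ is $s$-regular. Proposition
\ref{prop:band}(1) gives this for $s=c\alpha_H$. For small $q$ and $s=(1-C_2q)\alpha_H$, we have
\[
p^2e^{2s\gamma_*}=p^{2C_2q}\le e^{-2C_2q^2}\le1-C_2q^2,
\]
so Propositions \ref{prop:band}(2) and \ref{prop:imp} cover $\Sigma$. Finally, we take
$C\ge C_2$ so large that $1-Cq\le0$ whenever $q$ is not small. \qed

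\section{The band edge: monotonicity gives the exact exponent}\label{sec:edge}

Throughout this section $s=\alpha_H$, and we assume \eqref{eq:dilute} with $c_0$ small.
Then $q$ and $q(\lambda+2)\gamma_*$ are small. Since $\gamma'(E)\ge1/E$, we have
\begin{equation}\label{eq:slack}
pe^{s\gamma(E)}=e^{-s(\gamma_*-\gamma(E))}
\le\exp\Big(-\frac{q\,(\lambda+2-E)}{(\lambda+2)\gamma_*}\Big),\qquad2\le E\le\lambda+2 .
\end{equation}
We fix $0<\eps\le\eps_0$ and two energies
\[
E_1,E_2\in[\lambda+2-\eps,\ \lambda+2-\eps/2].
\]
The constant $\eps_0$ depends only on $\lambda_0$ and is chosen in Lemma \ref{lem:bad}. We
require from the outset that $\sqrt{\eps_0}\le\frac15\min\{1,\lambda_0\}$. At both energies we
then have $\rho\le\rho_0:=e^{-\gamma(2+\lambda_0/2)}<1$.

\subsection{Admissible functions and the main estimate}

At each of the two energies we use the coordinates
\[
y=\frac{m-\rho}{1-\rho m},\qquad
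t=\begin{cases}y,&|y|\le1,\\2-1/y,&|y|>1.\end{cases}
\]
The map $f_0$ acts by $y\mapsto\rho^2y$. The coordinate $t$ identifies $\RP$ with
$\R/4\Z=[-1,3)$, and it has the same orientation as $m$. In this coordinate the derivative of
$g\in SL(2,\R)$ at the direction of $v$ is $\|v\|_*^2/\|gv\|_*^2$, where
\[
\|v\|_*=\max\{|v_2-\rho v_1|,|v_1-\rho v_2|\},\qquad c|v|\le\|v\|_*\le C|v| .
\]
This derivative is continuous. It is monotone on each of at most four arcs, because on
each of them it is the square of a ratio of two nonvanishing linear forms. Its logarithm
therefore has total variation at most $C(1+\log\|g\|)$.

\begin{defn}
A $C^1$ function $\phi:[-1,3)\to\R$ is \emph{admissible} if $\phi'>0$ and $\log\phi'$ has
total variation at most one. Its \emph{slope} is $\sigma(\phi)=\inf\phi'$. Thus
$\sigma(\phi)\le\phi'\le e\,\sigma(\phi)$.
\end{defn}

\begin{lemma}\label{lem:cut}
Let $\phi$ be admissible and $g\in SL(2,\R)$. Then $[-1,3)$ is a union of at most
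$C(1+\log\|g\|)$ intervals, on each of which $\phi\circ g$ agrees with an admissible function.
If such an interval contains the direction of $v$, the slope of this function is at least
$c\,\sigma(\phi)|v|^2/|gv|^2$.
\end{lemma}

\begin{proof}
Cut at the preimage of $t=-1$. Cut further so that $\log(\phi\circ g)'$ has variation at most
one on each piece, and extend from each piece by affine functions.
\end{proof}

Let $t_1,t_2$ be independent, where $t_i$ has law $\nu_{E_i}$ in the coordinate $t$ of the
energy $E_i$. For a pair of admissible functions, we write
\[
\cA=\{|\phi_1(t_1)+\phi_2(t_2)|\le1\},\qquad\sigma=\sigma(\phi_1)\sigma(\phi_2).
\]

\begin{proposition}\label{prop:edge}
For every admissible pair, $\Pp(\cA)\le C\sigma^{-s/2}$.
\end{proposition}

The proof is a bootstrap. By Proposition \ref{prop:imp}, both energies are $s/2$-regular.
Hence $\nu_{E_i}(I)\le C'|I|^{s/4}$ for every arc $I$. Conditioning on the variable with the
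smaller slope, we obtain $\Pp(\cA)\le C'\sigma^{-s/8}$. For $\Gamma\ge1$ we may therefore
define
\[
W(x)=\min\{x^{s/2},\Gamma x^{s/8}\},\qquad M=\sup W(\sigma)\,\Pp(\cA)<\infty,
\]
where the supremum is over all admissible pairs. We will show that $M\le C$ and let
$\Gamma\to\infty$. The function $W$ is increasing, and
\begin{equation}\label{eq:W}
W(ux)\le\max\{u^{s/2},u^{s/8}\}\,W(x),\qquad u,x>0 .
\end{equation}

We realize each $t_i$ as the point $x_0$ of a sequence $x_{k-1}=f_{\omega_k}(x_k)$ as in (F2).
The two sequences are independent, and we call them the two \emph{sides}. Fix a side, a word
$w$ of length $n\ge1$, and a Borel set $J\subset\RP$. Let $\Lambda$ be the supremum of
$|A_wv|/|v|$ over the directions in $J$. The point $x_n$ has the same law as $x_0$ and is
independent of $\omega_1,\dots,\omega_n$. Applying Lemma \ref{lem:cut} to $A_w$, keeping only
the intervals that meet $J$, and using \eqref{eq:W}, we obtain
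\begin{equation}\label{eq:word}
W(\sigma)\,\Pp\big(\cA,\ (\omega_1,\dots,\omega_n)=w,\ x_n\in J\big)
\le Cn\gamma_*\,p_w\max\{\Lambda^s,\Lambda^{s/4}\}\,M .
\end{equation}
In all cases $\Lambda\le(\lambda+4)^n$, so the maximum is at most $e^{C_3qn}$, where $C_3$
depends only on $\lambda_0$.

\subsection{Exits from the monotone region}

Put $\tau=(1-\rho_0)/24$, and fix the least integer $K$ with $\rho_0^{2K}\le\tau/3$. Let
\[
G=\{-\tau\le y\le1\}.
\]
On $G$ we have $t=y$ and $m\le1$. A visit to the complement of $G$ essentially requires a run
of impurities whose length is of order $\eps^{-1/2}$. The next lemma exploits this.

\begin{lemma}\label{lem:bad}
If $\eps_0$ is small, then for either side and all $0\le j\le K$,
\[
W(\sigma)\,\Pp(\cA,\ x_j\notin G)\le\tfrac1{12}\,q^2\eps M .
\]
\end{lemma}

\begin{proof}
Let $r=\lfloor\eps^{-1/2}/4\rfloor$. Call a word \emph{good} if it does not contain $r$
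consecutive ones. Let $w$ be a good word of length $n\ge K+2$, with $n_0$ zeros and $n_1$ ones.
We claim that
\begin{equation}\label{eq:grow}
|A_w^{-1}v|\ge(\lambda+4)^{-C}(1+\lambda/2)^{n_0}\,2^{-n_1}|v|
\quad\text{if the direction of $v$ is not in }G .
\end{equation}

1. Let $F$ be the matrix that exchanges the two coordinates. Then $A_i^{-1}=FA_iF$, so
$|A_w^{-1}v|=|A_{w_n}\cdots A_{w_1}Fv|$. Let $u_0$ be the direction of $Fv$ in the coordinate
$m$, and put $u_k=f_{w_k}(u_{k-1})$. Since $F$ acts by $y\mapsto1/y$, we have
$-1/\tau<y(u_0)<1$. Hence $u_0<1$, or $u_0=\infty$, or $u_0\in(1/\rho,\infty)$.

On $(1/\rho,\infty)$ the function $y$ is increasing and less than $-1$. For $u$ in this
interval, $f_i(u)$ is negative or infinite, or else $f_i(u)\ge f_0(u)>u$. So we have
$1<|y(u_k)|\le\rho^{2k}/\tau$ as long as the orbit stays in the interval, and this is
impossible for $k=K$. As $f_i(\infty)=0$, there is in all cases an index $k_0\le K+1$ with
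$u_{k_0}\le1$.

2. If $u\le1+a$ with $0\le a\le\sqrt\eps/2$, our requirement on $\eps_0$ gives
\[
0<f_0(u)\le\frac1{1+\lambda/2},\qquad 0<f_1(u)\le\frac1{1-\eps-a}\le1+a+2\eps .
\]
Since $w$ is good and $2r\eps\le\sqrt\eps/2$, these bounds apply at every step after $k_0$.
Thus, for $k>k_0$, we have $0<u_k\le2$, and $u_k\le(1+\lambda/2)^{-1}$ when $w_k=0$.
Step $k$ multiplies the first coordinate of the vector by $1/u_k$. After step $k_0+1$ this
coordinate is at least one third of the norm in absolute value. The first $k_0+1$ steps
affect the estimate only by a factor $(\lambda+4)^C$. This proves \eqref{eq:grow}.

3. We apply \eqref{eq:word} to all words $w'w$ with $w'$ of length $j$ and $w$ of length $n$,
taking $J=A_w^{-1}(\RP\setminus G)$. If $w$ is good, \eqref{eq:grow} gives
\[
\max\{\Lambda^s,\Lambda^{s/4}\}\le C(1+\lambda/2)^{-sn_0/4}\,2^{sn_1}.
\]
We have $s\log(1+\lambda/2)\ge cq$ and $s\le Cq$, so for small $q$
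\[
\big(p(1+\lambda/2)^{-s/4}+q2^s\big)^n\le e^{-cqn}.
\]
The words $w$ that are not good have total probability at most $nq^r$. Therefore
\[
W(\sigma)\,\Pp(\cA,\ x_j\notin G)\le Cn\gamma_*\big(e^{-cqn}+nq^re^{C_3qn}\big)M .
\]
Take $n=\lceil r\log(1/q)/(2C_3q)\rceil$. Since $n\le Crq^{-2}$ and $\gamma_*\le1/q$, the
right side is at most $Cr^2q^{cr-5}M$. Since $\eps\ge1/(64r^2)$, this is at most
$Cr^4q^{cr-7}\cdot q^2\eps M$. As $q\le\frac12$, we have $Cr^4q^{cr-7}\le\frac1{12}$ once $r$
exceeds a constant depending only on $\lambda_0$. This fixes $\eps_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:edge}}

We first observe that inside $G$ an impurity produces a definite displacement to the right:
\begin{equation}\label{eq:push}
x\in G\ \text{ and }\ f_1(x)\in G\quad\Longrightarrow\quad t(f_1(x))\ge7\tau .
\end{equation}
Indeed, $f_1(m)\ge1/(2-m)$ for $m\le1$. The map $m\mapsto1/(2-m)$ increases $1/(1-m)$ by one,
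so it increases
\[
\frac1{1-y}=\frac\rho{1+\rho}+\frac{1-\rho}{1+\rho}\cdot\frac1{1-m}
\]
by at least $12\tau$. Starting from $y\ge-\tau$, we arrive at $1/(1-y)\ge1+11\tau$. Since
$\tau\le\frac1{24}$, this implies $y\ge7\tau$.

Now fix an admissible pair, and write $\sigma_i=\sigma(\phi_i)$. By symmetry we may assume
$\sigma_1\ge\sigma_2$. If $\sigma_1\le2/\tau$, then $W(\sigma)\Pp(\cA)\le C$. Assume therefore
that $\tau\sigma_1>2$. With $\Delta_i=\phi_i(t_i)-\phi_i(0)$ and $d=-\phi_1(0)-\phi_2(0)$, we have
\[
\cA=\{|\Delta_1+\Delta_2-d|\le1\}.
\]

\emph{Case 1: $d\le3\tau\sigma_1$.} In this case the first site of side one cannot carry an
impurity. To see this, suppose that $\omega_1=1$ and $x_0,x_1\in G$ on side one, and that
$x_0\in G$ on side two. By \eqref{eq:push}, $t_1\ge7\tau$, while $t_2\ge-\tau$. As both
functions are increasing,
\[
\Delta_1+\Delta_2-d\ge(7-e-3)\tau\sigma_1>1,
\]
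so $\cA$ does not occur.

Thus, apart from three events covered by Lemma \ref{lem:bad}, the event $\cA$ forces
$\omega_1=0$ and $x_1\in G$ on side one. Then $t_1=\rho^2t(x_1)$, with $\rho$ taken at $E_1$.
The function $t\mapsto\phi_1(\rho^2t)$ is admissible, with slope at least $\rho^2\sigma_1$.
By \eqref{eq:W}, this part of $\cA$ contributes at most $p\rho^{-s}M$ to $W(\sigma)\Pp(\cA)$.
By \eqref{eq:slack}, $p\rho^{-s}\le e^{-q^2\eps}\le1-q^2\eps/2$. Altogether,
\begin{equation}\label{eq:contract}
W(\sigma)\,\Pp(\cA)\le\big(1-\tfrac14q^2\eps\big)M .
\end{equation}

\emph{Case 2: $d>3\tau\sigma_1$.} In this case an early impurity is required. On $\cA$ we have
$\Delta_1+\Delta_2\ge\frac52\tau\sigma_1$, so $t_i\ge5\tau/(4e)>\tau/3$ for some $i$. But if
$x_K\in G$ and $\omega_1=\dots=\omega_K=0$ on side $i$, then $t_i\le\rho_0^{2K}\le\tau/3$.

Thus, apart from two events covered by Lemma \ref{lem:bad}, one of the first $K$ sites on one
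of the sides carries an impurity. By \eqref{eq:word}, this part contributes at most
$CK^2q\gamma_*e^{C_3qK}M$, which is at most $M/2$ for small $c_0$. So \eqref{eq:contract}
holds again.

Taking the supremum over admissible pairs gives $M\le\max\{C,(1-q^2\eps/4)M\}$. Since $M$ is
finite, $M\le C$. \qed

\subsection{Completion of the proof of Theorem \ref{thm:exact}}

By \eqref{eq:upper}, it remains to prove that $N$ is $s$-H\"older continuous.

\emph{Away from the edge.} Let $2+\eps_1\le E\le\lambda+2-\eps_0/2$. By \eqref{eq:slack}, we
have $p^2e^{2s\gamma(E)}\le1-C_2q^2$ if $c_0$ is small in terms of $\eps_0$ and $C_2$. By
Propositions \ref{prop:band}(2) and \ref{prop:imp}, every $E\in\Sigma$ with
$E\le\lambda+2-\eps_0/2$ is $s$-regular. Lemma \ref{lem:reg} shows that $N$ is $s$-H\"older
continuous on $(-\infty,\lambda+2-\eps_0/2]$.

\emph{Near the edge.} Let $E=\lambda+2-\eps$ with $0<\eps\le\eps_0$, and let $E'=E+\delta$ with
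$0<\delta\le\eps/2$. We take $E_1=E$ and $E_2=E'$. On the event in \eqref{eq:diag}, the points
$t_1$ and $\iota_j(t_2)$ are within distance $C\delta$ in $\R/4\Z$, where $\iota_j$ is read as a
map from the coordinate of $E_2$ to that of $E_1$.

The map $\iota_j$ reverses orientation. By the argument of Lemma \ref{lem:cut}, the function
$-\iota_j$ therefore agrees, on each of at most $C_\lambda$ intervals, with an admissible
function $\phi$ of slope at least $1/C_\lambda$. Here $C_\lambda$ depends only on $\lambda$
and $\lambda_0$. The event is thus covered by at most $3C_\lambda$ events of the form
\[
|t_1+\phi(t_2)+4k|\le C\delta,\qquad k\in\{-1,0,1\}.
\]
We divide by $C\delta$ and apply Proposition \ref{prop:edge}. This yields
\begin{equation}\label{eq:final}
N(E+\delta)-N(E)\le C_\lambda\delta^s ,
\end{equation}
with a constant independent of $\eps$.

If $\delta>\eps/2$, we sum \eqref{eq:final} over the dyadic intervals that accumulate at
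$\lambda+2$. Since $N$ is continuous, and constant beyond $\lambda+2$, we get
\[
N(E+\delta)-N(E)\le C_\lambda\sum_{j\ge1}(2^{-j}\eps)^s\le\frac{C_\lambda}{1-2^{-s}}\,\delta^s .
\]
Hence $N$ is $s$-H\"older continuous on $[\lambda+2-\eps_0,\infty)$ as well. \qed

\appendix

\section{Proof of the increment formula}\label{app:incr}

We prove Lemma \ref{lem:incr}. Let $H_{[1,n]}$ be the restriction of $H_\omega$ to $[1,n]$.
For $0\le j\le n$, let $Q_j$ be obtained from it by subtracting $E$ from the first $j$ diagonal
entries and $E'$ from the others. Let $k_j$ be the number of negative eigenvalues of $Q_j$. Then
\[
N(E')-N(E)=\lim_{n\to\infty}\frac1n\,\E(k_0-k_n)
=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\E(k_{j-1}-k_j).
\]
The matrices $Q_{j-1}$ and $Q_j$ differ only at site $j$, so $k_{j-1}-k_j\in\{0,1\}$. Removing
that site leaves the blocks $H_{[1,j-1]}-E$ and $H_{[j+1,n]}-E'$. Put
\[
m_j=f_{\omega_{j-1}}\circ\dots\circ f_{\omega_1}(0)\ \text{ at energy }E,\qquad
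m_j'=f_{\omega_{j+1}}\circ\dots\circ f_{\omega_n}(0)\ \text{ at energy }E'.
\]
If both numbers are finite, the blocks are invertible. The Schur complements at site $j$ of
$Q_{j-1}$ and $Q_j$ are then $\lambda\omega_j+m_j+m_j'-E'$ and $\lambda\omega_j+m_j+m'_j-E$.
By the additivity of inertia,
\[
k_{j-1}-k_j=\mathbf 1\{E\le\lambda\omega_j+m_j+m_j'<E'\}.
\]
The variables $\omega_j$, $m_j$, $m_j'$ are independent. By (F1), the laws of $m_j$ and $m'_j$
converge to $\nu_E$ and $\nu_{E'}$ as $j$ and $n-j$ tend to infinity. These limits have no atoms,
so $\E(k_{j-1}-k_j)$ converges to the probability in Lemma \ref{lem:incr}. \qed

\end{document}
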